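\documentclass[leqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\numberwithin{equation}{section}

\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vep}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\re}{\operatorname{Re}}

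\title{Correlations of multiplicative functions at all scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for any number of multiplicative functions $f_1,\dots,f_k$ with values in the unit disc,
$$
\lim_{N\to\infty}\frac1N\sum_{n\le N}e^{2\pi in\alpha}f_1(a_1n+b_1)\cdots f_k(a_kn+b_k)=0
$$
as soon as the product $f_1\cdots f_k$ is non-pretentious or $\alpha$ is irrational. There is no logarithmic weight and no exceptional set of $N$. In particular, Elliott's conjecture holds for the autocorrelations of odd order of every real-valued function.
\end{abstract}

\maketitle

\section{Introduction}

Let $\U$ be the closed unit disc and $e(t):=e^{2\pi it}$. In the terminology of Granville and Soundararajan \cite{Gr-So}, a multiplicative function $f:\N\to\U$ is {\em non-pretentious} if
\beq\label{nonpret}
\sum_p\frac{1-\re\big(f(p)\ov{\chi(p)}p^{-it}\big)}p=\infty
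\eeq
for every Dirichlet character $\chi$ and every $t\in\R$. Elliott's conjecture \cite{El} predicts that, for distinct $h_1,\dots,h_k$,
\beq\label{elliott}
\lim_{N\to\infty}\frac1N\sum_{n\le N}f_1(n+h_1)\cdots f_k(n+h_k)=0
\eeq
whenever one of the $f_j$ is non-pretentious in a uniform sense.\footnote{The need for uniformity in $t$ was found in \cite{Ma-Ra-Ta}. It is automatic for real-valued functions, see Appendix~C there.} For the M\"obius function this is the Chowla conjecture, which implies Sarnak's conjecture \cite{Sa} on zero entropy systems.

Since Tao's entropy decrement argument \cite{Ta1}, progress on these problems has mostly concerned logarithmic averages. One can often return to Ces\`aro averages at the price of discarding some values of $N$. This was done for the Chowla conjecture in \cite{Go-Kw-Le}, \cite{Ta}, and for M\"obius orthogonality by Gomilko, Lema\'nczyk and de la Rue \cite{Go-Le-Ru}. For general $k$, the main result of this kind is due to Tao and Ter\"av\"ainen \cite{Ta-Te1}, \cite{Ta-Te2}. They proved \eqref{elliott} along a set of logarithmic density one when, for $f=f_1\cdots f_k$, no series in \eqref{nonpret} has partial sums $o(\log\log x)$. For certain powers of a single function, Klurman, Mangerel and Ter\"av\"ainen \cite{Kl-Ma-Te} relaxed this hypothesis to \eqref{nonpret}, but only along a set of full upper doubly logarithmic density.\footnote{They also obtain \eqref{elliott} for all $N$ for some functions equal to $1$ outside a set of primes of relative density zero.} In another direction, Frantzikinakis and Host \cite{Fr-Ho}, \cite{Fr-Ho1} proved that the logarithmic correlations of arbitrary multiplicative functions vanish after a twist by $e(n\alpha)$ with $\alpha$ irrational. Very recently, the exceptional set was removed for $k=2$ in \cite{OAI}, by a spectral analysis of divisor graphs.

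We remove it, for every $k$, from both the theorem of Tao and Ter\"av\"ainen and that of Frantzikinakis and Host.

\begin{Th}\label{t:main}
Let $f_1,\dots,f_k:\N\to\U$ be multiplicative, let $a_j\ge1$ and $b_j\ge0$ be integers, and let $\alpha\in\R$. If $f_1\cdots f_k$ is non-pretentious, or if $\alpha$ is irrational, then
\[
\lim_{N\to\infty}\frac1N\sum_{n\le N}e(n\alpha)\prod_{j=1}^kf_j(a_jn+b_j)=0.
\]
\end{Th}

For $k=1$ this contains the classical theorems of Hal\'asz (in qualitative form) and Daboussi. The hypothesis on the product is weaker than the one in \cite{Ta-Te2}. It cannot be replaced by \eqref{nonpret} for one factor, as the example $f(n)\ov{f(n+1)}$ of \cite{Ma-Ra-Ta} shows.

\begin{Cor}\label{c:real}
Let $f:\N\to[-1,1]$ be multiplicative and non-pretentious. Then \eqref{elliott} holds with $f_1=\dots=f_k=f$ for every odd $k$. If $f$ takes only the values $\pm1$, then each of the eight possible values of $(f(n),f(n+1),f(n+2))$ occurs with natural density $1/8$.
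\end{Cor}

The second assertion also uses \cite{OAI}, which is not needed elsewhere. Recall that a (Ces\`aro) {\em Furstenberg measure} of $f$ is a limit point of $\frac1N\sum_{n\le N}\delta_{S^nf}$, where $S$ is the shift on $\U^{\N}$.

\begin{Cor}\label{c:furst}
Let $f:\N\to\U$ be multiplicative, and let $|\zeta|=1$. Assume that $\zeta^m=1$ for each $m\ge1$ for which $f^m$ is pretentious. Then every Furstenberg measure of $f$ is invariant under $x\mapsto\zeta x$.
\end{Cor}

When $\alpha=0$ and the product is pretentious, Theorem~\ref{t:main} says nothing. So we obtain neither the Chowla conjecture in even order nor Sarnak's conjecture.

The exceptional scales come from the following step. Multiplication by a prime $p\approx P$ turns a correlation at scale $X$ into one at scale $PX$, restricted to multiples of $p$. If the functions can be described on intervals of length $P$ by $o(P/\log P)$ bits, a union bound removes the restriction (cf.\ \cite{Ta1} and the theorem on few sign patterns in \cite{Ta-Te2}). The entropy decrement argument replaces this hypothesis, but only for most $X$. We replace the functions by dual functions and show that these do have such a short description on the integers that matter. The main step is Proposition~\ref{p:step}, which raises the rate of a description to the power $4/3$ with almost no loss of accuracy. Iterating it makes the rate fall doubly exponentially, and this pays for all the other losses.

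Several ideas are borrowed. Multiplying by auxiliary primes in order to work at a single scale is the ``padding'' of \cite{OAI}. Our descriptions overlap as the local codes of Tanner \cite{Tan} do, and we choose what to reveal by the pinning argument of \cite{Mo}, \cite{Ra-Tan}. The last section of the proof adapts the type~II argument of Green and Tao \cite{Gr-Ta3}; its overall plan follows \cite{Ta-Te1}.

Section~\ref{s:func} reduces the theorem to two propositions, which are proved in Sections~\ref{s:codes}--\ref{s:nil}. The remaining sections contain applications.

As for notation, $\E_{x\in J}$ is the average over a finite set $J$. The letters $p,\ell$ denote primes. For a finite set $B$ of primes we put $\sigma(B):=\sum_{p\in B}1/p$. A {\em bin} of width $\gamma$ is the set of primes in $(P,e^\gamma P]$, where $\log P\in\gamma\Z$, and a {\em block} is a union of consecutive bins. A {\em random bin} of a block is chosen with probability proportional to $\sigma(B)$. Primes are counted by the prime number theorem with the classical error term. We use Bernstein's inequality in the following form \cite[Chapter~2]{Bo-Lu-Ma}. Let $E\ge1$, and suppose that each of $e^{O(E)}$ random variables $\xi$ is a sum of independent centred terms bounded by $b$, with total variance at most $v$. Then
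\beq\label{bern}
\E\max|\xi|\ll\sqrt{vE}+bE.
\eeq

\section{Functional formulation of the main result}\label{s:func}

Only multiplicativity at bounded primes will be used. Fix $Q\ge2$, and let $\cS$ be the set of positive integers all of whose prime factors exceed $Q$. The parameter $X$ tends to infinity along a sequence. Functions on $\N$ may depend on $X$, whereas all other parameters are fixed first. We omit terms that tend to zero as $X\to\infty$.

Let $u$ be a completely multiplicative function of modulus one on $\cS$. We call $F:\N\to\U$ {\em $u$-equivariant} if, for each $a\in\cS$, we have $F(an)=u(a)F(n)$ for all $n$ once $X$ is large.

\begin{Th}\label{t:func}
Let $F_j$ be $u_j$-equivariant for $1\le j\le k$, let $h_j\ge0$ be distinct integers, and put $g:=u_1\cdots u_k$. Assume that either $\alpha$ is irrational, or $\alpha=0$ and $g$ is non-pretentious. Then
\beq\label{corr}
\E_{X<m\le2X}\,e(m\alpha)\prod_{j=1}^kF_j(m+h_j)\to0.
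\eeq
\end{Th}

\begin{proof}[Proof of Theorem~\ref{t:main}]
It suffices to average over $(N,2N]$. If $\sum_p(1-|f_j(p)|)/p=\infty$ for some $j$, then $|f_j|$ has mean zero and we are done. Otherwise, choose $u_j(p)$ of modulus one with $f_j(p)=|f_j(p)|u_j(p)$. Let $n_Q$ be the $Q$-smooth part of $n$, and set $\tilde f_j(n):=f_j(n_Q)u_j(n/n_Q)$. The upper mean of $|f_j-\tilde f_j|$ is at most
\[
\sum_{p>Q}\Big(\frac{1-|f_j(p)|}p+\frac2{p^2}\Big).
\]
So we may replace $f_j$ by $\tilde f_j$, with $Q$ arbitrarily large. Moreover, $u_1\cdots u_k$ is non-pretentious if $f_1\cdots f_k$ is.

Put $A:=a_1\cdots a_k$, $A_j:=A/a_j$ and $m:=An$. Then $\tilde f_j(a_jn+b_j)=F_j(m+A_jb_j)$, where $F_j(m):=\one_{A_j\mid m}\tilde f_j(m/A_j)$ is $u_j$-equivariant. The remaining factor is $\one_{A\mid m}e(m\alpha/A)$, and $\one_{A\mid m}$ is $1$-equivariant. If $\alpha$ is rational, this factor is periodic. It is then a linear combination of functions $\one_{r\mid m}\chi(m/r)$, which are $\chi$-equivariant for large $Q$. We multiply together the functions having the same shift and apply Theorem~\ref{t:func}.
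\end{proof}

In proving Theorem~\ref{t:func} we may assume $k\ge2$. Let $\Omega:=(X,2X]$, and let $\Phi:\Omega\to\U$, $u$ and $Y>Q$ be given. Write $n=ar$, where $a$ is the part of $n$ composed of primes in $(Q,Y]$. Let $\Phi_Y(n)$ be $u(a)$ times the average of $\ov{u(a')}\Phi(a'r)$ over all $a'$ composed of such primes with $a'r\in\Omega$; an empty average is $0$. Then $\Phi_Y(pn)=u(p)\Phi_Y(n)$ for $Q<p\le Y$. On $\Omega$, the map $\Phi\mapsto\Phi_Y$ is the orthogonal projection onto the restrictions of functions with this property.

We call a $u_j$-equivariant function $G_j$ a {\em dual function} if
\[
\lim_{Y\to\infty}\limsup_{X\to\infty}\ \E_{m\in\Omega}|G_j(m)-\Phi_Y(m)|^2=0,
\]
where $u=u_j$ and, for some $u_l$-equivariant functions $F_l'$,
\beq\label{Phi}
\Phi(m)=e\big((h_j-m)\alpha\big)\prod_{l\ne j}\ov{F'_l(m+h_l-h_j)}.
\eeq

\begin{Lemma}\label{l:dual}
Suppose that \eqref{corr} fails. Then, along a subsequence, there are dual functions $G_1,\dots,G_k$ and numbers $1<\beta_1<\beta_2<2$ such that
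\beq\label{corrG}
\E_{\beta_1X<m\le\beta_2X}\,e(m\alpha)\prod_jG_j(m+h_j)\to\fc\ne0.
\eeq
\end{Lemma}

\begin{proof}
Take $j=1$ and $F_l'=F_l$ in \eqref{Phi}, so that the average in \eqref{corr} is $\langle F_1,\Phi\rangle$ in $L^2(\Omega)$. Along a subsequence, $\|\Phi_Y\|$ converges for each $Y$, and the limits decrease with $Y$. Put $G_1:=\Phi_{Y(X)}$, with $Y(X)\to\infty$ slowly. By Pythagoras' theorem, $G_1$ is a dual function. Also $\langle F_1,\Phi\rangle=\langle F_1,G_1\rangle$, so $\langle G_1,\Phi\rangle=\|G_1\|^2$ stays away from $0$. Thus \eqref{corr} still fails with $G_1$ in place of $F_1$. Repeat this for $j=2,\dots,k$, and take $\beta_1$, $\beta_2$ close to $1$, $2$.
\end{proof}

Given $\gamma>0$, $P>1$ and $b\in\cS$, let $\cP_b$ be the set of primes in $(P/b,e^\gamma P/b]$. For a tuple $\bA=(A_1,\dots,A_k)$ of functions $\N\to\U$, set
\[
T_b(P,\bA):=\E_{p\in\cP_b}\,\ov{g(bp)}\;\E_{1\le y\le P/b}\prod_jA_j(by+h_jbp).
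\]
Here $y$ is not required to be a multiple of $p$.

\begin{Prop}\label{p:dense}
Let $\alpha$ be zero or irrational, and let dual functions $G_j$ satisfy \eqref{corrG}. Then $\alpha=0$, and there is $\gamma\in(0,1/2)$ with the following property. For every $K$ there are arbitrarily large $P$, and a random tuple $\bA$ for each of them, such that
\[
|\E\,T_b(P,\bA)-\fc|\le|\fc|/2\qquad\text{for all }b\in\cS\cap[2,K].
\]
\end{Prop}

\begin{Prop}\label{p:nil}
Let $g$ be non-pretentious and $\gamma\in(0,1/2)$. There are finitely supported probability measures $\pi_i$ on $\cS\setminus\{1\}$ with the following property. If $P_n\to\infty$ and $v_b=\lim_nT_b(P_n,\bA_n)$ exists for all $b$, then $\sum_b\pi_i(b)v_b\to0$ as $i\to\infty$.
\end{Prop}

\begin{proof}[Proof of Theorem~\ref{t:func}]
If \eqref{corr} fails, apply Lemma~\ref{l:dual} and Proposition~\ref{p:dense}, and let $K,P\to\infty$. The laws of the vectors $(T_b(P,\bA))_b$ have a weak limit point on $\U^{\cS}$. It is carried by vectors $v$ as in Proposition~\ref{p:nil}, and $|\E v_b-\fc|\le|\fc|/2$ for all $b>1$. Hence $|\E\sum_b\pi_i(b)v_b|\ge|\fc|/2$ for all $i$. This contradicts dominated convergence.
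\end{proof}

\section{Compression of dual functions}\label{s:codes}

Fix dual functions $G_1,\dots,G_k$. Implied constants may depend on $k$ and the $h_j$.

A {\em frame} $(\cD,D,H,\nu)$ consists of a finite set $\cD\subset\cS$ of squarefree numbers, a real $D\ge1$, a power of two $H\ge\max(\cD\cup\{4\})$, and a weight $\nu$ of the following form. Let $\E_d$ be the average over $d\in\cD$ with weights proportional to $1/d$, and put
\[
\nu^\circ(x):=\E_d\,d\,\one_{d\mid x}.
\]
Then $\nu=\nu^\circ\one_T$, where $\one_T(x)$ depends only on which prime factors of elements of $\cD$ divide $x$. The {\em defect} of the frame is the mean of $\nu^\circ-\nu$ plus $\E_d\min(1,|\log(d/D)|)$. A {\em window} is an interval $W=(y_0,y_0+H]$ with $H\mid y_0$. Note that $\nu^\circ$ has mean $1$, that $\nu^\circ\le H$, and that $\sum_{y\in W}\nu^\circ(y)\le2H$.

A {\em code} on the frame consists of:
\begin{itemize}
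\item an integer $M$, divisible by $H$ and by all $d\in\cD$, with no prime factor above $H$;
\item a number $E\ge\log H$, and sets $\cC(r)\subset\U^H$ with at most $e^E$ elements, for $r\in\Z/M\Z$;
\item functions $c_1,\dots,c_k:\N\to\U$ whose restrictions to each window $(y_0,y_0+H]$ belong to $\cC(y_0\bmod M)$.
\end{itemize}
Only the $c_j$ and the $\cC(r)$ depend on $X$. The code has {\em rate at most} $\rho$ if $E\|\nu\|_\infty\le\rho H$. Its {\em error} is
\[
\sum_j\E_{DX<x\le2DX}\,\nu(x)|G_j(x)-c_j(x)|^2.
\]

The goal of this section is the following result. For a set $B$ of primes, let
\[
w_B(x):=\sigma(B)^{-1}\#\{p\in B:\ p\mid x\}.
\]
Let $v_B(x):=\sigma(B)^{-1}$ if exactly one $p\in B$ divides $x$, and $v_B(x):=0$ otherwise. For a tuple $\bB=(B_1,\dots,B_r)$ of disjoint sets with $\sigma(B_i)\le1$, let $w_\bB$, $v_\bB$ and $\sigma(\bB)$ denote the corresponding products, and put $\tau(\bB):=\sum_i\sigma(B_i)$. Then $w_\bB$ has mean $1$, and $w_\bB-v_\bB\ge0$ has mean at most $\tau(\bB)$.

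\begin{Prop}\label{p:step}
Let $\eta>0$ be small, $n:=\lceil2\log_2(1/\eta)\rceil$, $U\ge\eta^{-5}$ and $U':=U\exp(\eta^{-4})$. For $1\le i\le n$, let the $i$-th block consist of the bins of width $\eta^2$ whose left endpoint $P$ satisfies
\[
Ue^{(i-1)/\eta^3}\le\log P<Ue^{i/\eta^3}.
\]
Suppose that a frame of defect at most $1/2$, with $\log H\le U$, carries a code of rate at most $\rho\le U'^{-20n}$.

Let $\bB$ consist of one bin from each block, and let $\Pi$ be the product of their left endpoints. Then there is a code of rate at most $\rho^{4/3}$ on a frame
\[
(\cD\cdot B_1\cdots B_n,\ D\Pi,\ H',\ \nu v_\bB),\qquad H\Pi\le H'\le4H\Pi,\quad\log H'\le U'.
\]
The defect increases by $O(\eta)$. If the bins are random and independent, the expected error increases by $O(\eta)$.
\end{Prop}

We need three lemmas. The first provides the code from which the iteration starts.

\begin{Lemma}\label{l:base}
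Let $\vep>0$ and $C_0\ge1$. For all large $Z$ there is a frame of defect at most $\vep$, built from primes above $Z$, which carries a code of error at most $\vep$ and rate at most $(\log H)^{-C_0}$.
\end{Lemma}

\begin{proof}
We treat one function $G=G_j$; the frame will serve for all of them. Let $\delta$ be small in terms of $\vep$, and choose $Y$ such that $G$ is within $\delta$ of $\Phi_Y$ in $L^2(\Omega)$. Discard those $m$ whose $(Q,Y]$-part exceeds a large constant. Then $G$ is within $2\delta$ of
\[
\Phi'(m)=\sum_{t\le T}\xi_t(m)\Phi(r_tm).
\]
Here the $r_t$ are positive rationals, $|\xi_t|\le1$, and $\xi_t(m)=0$ unless $m$ and $r_tm$ are integers in $\Omega$. Moreover, $\xi_t(m)$ depends only on $m$ modulo a fixed integer and on the position of $m/X$ relative to finitely many points. Constants below may depend on these data. We choose $L$ large, and then let $Z\to\infty$.

{\em The frame.} Take the bins of width $\gamma:=(\log Z)^{-4}$ with left endpoint in $[Z,Z^{e^L})$. There are $J\asymp_L(\log Z)^5$ of them. Put $n:=\lfloor\log Z\rfloor$, and let $\cD$ consist of all products of $n$ distinct primes from each bin. Put $\log D:=\E_d\log d$. The variance of $\log d$ is at most $J(n\gamma)^2=o(1)$. Let $H$ be the least power of two above $\max\cD$, so that $\log H\ll_L(\log Z)^7$. Set
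\[
\Lambda:=\sum_{d\in\cD}\frac1d,\qquad\deg x:=\#\{d\in\cD:d\mid x\},\qquad\Delta_\pm:=(n+1)^{(1\pm1/(4k))L}.
\]
Then $\nu^\circ=\deg/\Lambda$. Define $\nu:=\nu^\circ\one_{\Delta_-\le\deg\le\Delta_+}$.

Let $m$ be uniformly distributed modulo the primes in the bins, and let $d$ be random. By Chebyshev's inequality, the number $s$ of these primes dividing $m$ satisfies $|s-L|\le L/(4k)$, except with probability $O(1/L)$. Except with probability $o(1)$, they lie in distinct bins and do not divide $d$, and then $\deg(dm)=(n+1)^s$. Hence
\beq\label{deg}
\Delta_-\le\deg(dm)\le\Delta_+\quad\text{with probability }1-O(1/L)-o(1).
\eeq
In particular, the defect is at most $\vep$.

{\em The code.} For $x=dm$, equivariance and \eqref{Phi} give
\[
u_j(d)\Phi(r_tm)=\zeta(d)\,e(-\alpha r_tm)\prod_{l\ne j}\ov{F_l'\big(r_tx+(h_l-h_j)d\big)},\qquad|\zeta(d)|=1.
\]
We call the $k-1$ distinct integers $r_tx+(h_l-h_j)d$ the {\em inputs} of this term. Let $c^\circ(x)$ be the average of $u_j(d)\Phi'(x/d)$ over the divisors $d\in\cD$ of $x$, with two changes. The values of $F_l'$ at the inputs are rounded to a $\delta/(kT)$-net in $\U$, and terms having an input of degree below $\Delta_-$ are dropped. We have $G(x)=u_j(d)G(x/d)$, and \eqref{deg} also applies to the inputs. By Jensen's inequality, the average of $\nu|G-c^\circ|^2$ over $(DX,2DX]$ is at most $C\delta^2+O(1/L)+o(1)$, with $C$ absolute.

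Fix a window $(x_0,x_0+H]$. Its inputs lie in $T$ intervals of length $O(H)$. The set $V$ of integers of degree at least $\Delta_-$ in these intervals has $O(H\Lambda/\Delta_-)$ elements. Keep each of them independently with probability $\theta:=\Delta_-^{-1/k}$. In $c^\circ$, multiply the value at each input by $1/\theta$ if it is kept and by $0$ otherwise. This gives an unbiased estimate of $c^\circ(x)$. For fixed $x$ and $t$, each term shares an input with at most $k^2$ terms. So, where $\nu(x)>0$, the variance is
\[
O(\theta^{1-k}/\Delta_-)=O(\Delta_-^{-1/k})=o(1).
\]
Hence some sample $V'$ of size $O(\theta H\Lambda/\Delta_-+1)$ gives an estimate whose $\nu$-weighted squared error on the window is $o(H)$. We project this estimate to $\U$ and call it $c_j$.

Let $M$ be the product of $H$, the primes in the bins, and a fixed integer that clears the denominators of the $r_t$ and the moduli of the $\xi_t$. Write $x_0=r+Mt'$ with $0\le r<M$. Given $r$, the restriction of $c_j$ to the window is determined by three things:
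\begin{itemize}
\item the positions of $V'$ relative to the window, and the rounded values there;
\item the position of $x_0$ relative to $O(|\cD|)$ points;
\item the number $\alpha t'\bmod1$, which we may round to a multiple of $M^{-2}$.
\end{itemize}
We put $c_j=0$ on the boundedly many windows containing one of the points in the second item. So we may take
\[
E\ll(\theta H\Lambda/\Delta_-)\log H+Z^{e^L}.
\]
Now $\|\nu\|_\infty\le\Delta_+/\Lambda$ and $H\Lambda\ge|\cD|\ge2^J$. Therefore the rate is
\[
\ll\theta\,\frac{\Delta_+}{\Delta_-}\log H+2^{-J}\Delta_+Z^{e^L}\ll_L(\log Z)^{7-L/(4k)}.
\]
This is at most $(\log H)^{-C_0}$ if $L$ and then $Z$ are large.
\end{proof}

For the next two lemmas, fix a code of rate at most $\rho$. For a window $W=(y_0,y_0+H]$, put
\[
\langle\varphi\rangle_W:=\frac1H\sum_{y\in W}\nu(y)\varphi(y).
\]
Let $\cK_W$ be the set of functions $a\one_J$, where $a\in\cC(y_0)\cup\{1\}$ and $J$ is a subinterval of $W$. It has $e^{O(E)}$ elements. We write $\E_W$ for the average over the windows in $(0,4DX]$. Under $\E_W$, the residues of $y_0$ modulo primes above $H$ are uniform and independent of each other and of $y_0\bmod M$.

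\begin{Lemma}[Sampling Lemma]\label{l:sample}
If $\bB$ is a tuple of $r$ disjoint sets of primes above $H$, then
\[
\E_W\max_{a,a'\in\cK_W}\big|\langle a\ov{a'}(w_\bB-1)\rangle_W\big|\ll r\Big(\sqrt{\rho/\sigma(\bB)}+\tau(\bB)\Big).
\]
\end{Lemma}

\begin{proof}
We may assume $\rho\le\sigma(\bB)$. Write $w_\bB-1=\sum_i(w_{B_i}-1)\prod_{l<i}w_{B_l}$. In the $i$-th term, replace the product by $v:=\prod_{l<i}v_{B_l}$, at the cost $O(\tau(\bB))$. Condition on $y_0$ modulo $M$ and modulo the primes in $B_1,\dots,B_{i-1}$. This fixes $\nu$, $v$ and $\cK_W$.

Each $p\in B_i$ divides at most one $y\in W$. Hence $\langle a\ov{a'}v\,w_{B_i}\rangle_W$ is a sum of independent terms indexed by $p$, with total expectation $\langle a\ov{a'}v\rangle_W$. The terms are bounded by
\[
b:=\frac{\rho}{E\sigma(\bB)}\ge\frac{\|\nu\|_\infty}{H\sigma(\bB)},
\]
and their total variance is at most $b\langle v\rangle_W$. Now apply \eqref{bern}, and use $\E_W\langle v\rangle_W\le1$.
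\end{proof}

The bound extends to convex combinations of elements of $\cK_W$, however they are chosen. The next lemma concerns a function $G:\N\to\U$ that need not belong to the code. Put
\[
\beta(\bB):=\E_W\max_{a\in\cK_W}\big|\langle G\,\ov a\,(w_\bB-1)\rangle_W\big|.
\]

\begin{Lemma}\label{l:bias}
Let $\bB$ consist of independent random bins from $r$ disjoint blocks of primes above $H$. Let $L_i$ be the sum of $1/p$ over the $i$-th block, and put $\lambda:=\sum_i1/L_i$.

{\rm(a)} The function $\E_\bB w_\bB$ has mean square at most $e^\lambda$ on each residue class modulo $M$.

{\rm(b)} If $\lambda\le1$, and always $\sigma(\bB)\ge\sigma_*$ and $\tau(\bB)\le\tau_*$, then
\[
\E_\bB\,\beta(\bB)\ll\big(\lambda+r\sqrt\rho/\sigma_*+r\tau_*\big)^{1/2}.
\]
\end{Lemma}

\begin{proof}
(a) The average of $w_{B_i}(y)$ is $L_i^{-1}$ times the number of prime factors of $y$ in the $i$-th block. Its mean square is at most $1+1/L_i$, and different blocks are independent.

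(b) For each $W$ and $\bB$, let $a_\bB$ be a maximizing function, multiplied by a constant of modulus one so that the inner product is nonnegative. By the Cauchy--Schwarz inequality,
\[
\big(\E_\bB\beta(\bB)\big)^2\le\E_{\bB,\bB'}\E_W\big\langle a_\bB\ov{a_{\bB'}}(w_\bB-1)(w_{\bB'}-1)\big\rangle_W,
\]
where $\bB'$ is an independent copy of $\bB$. If the two tuples share no bin, write
\[
(w_\bB-1)(w_{\bB'}-1)=(w_\bB w_{\bB'}-1)-(w_\bB-1)-(w_{\bB'}-1)
\]
and apply Lemma~\ref{l:sample}. Otherwise, the average over $W$ is $O(\prod2/\sigma(B_i))$, the product being over the shared bins. The total contribution of these pairs is
\[
\ll\prod_i\Big(1+\sum_B\frac{\sigma(B)^2}{L_i^2}\cdot\frac2{\sigma(B)}\Big)-1=\prod_i\Big(1+\frac2{L_i}\Big)-1\ll\lambda.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:step}]
We treat one triple $G=G_j$, $c=c_j$, $u=u_j$. Each bin $B_i$, with left endpoint $P_i$, satisfies
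\[
1/U'\le\sigma(B_i)\le1/U,\qquad|B_i|\ge P_i^{0.9}.
\]
In this proof $d$ runs over the $N:=\prod|B_i|$ products of one prime from each bin, so $\Pi\le d\le e^{n\eta^2}\Pi$. Let $H'$ be the least power of two that is at least $H\max d$. Let $M'$ be the product of $M$, $H'$ and the primes in the bins. The assertions about the new frame are immediate. Note that $\nu(x/d)=\nu(x)$ when $d\mid x$.

For a function of pairs $(d,x)$ with $d\mid x$, put
\[
[\varphi]:=\E_{D\Pi X<x\le2D\Pi X}\,\frac{\nu(x)}{\sigma(\bB)}\sum_{d\mid x}\varphi(d,x).
\]
This amounts to choosing $d$ with weight proportional to $1/d$, and then averaging with weight $\nu(y)$ over $y=x/d$. The range of $y$ differs from $(DX,2DX]$ by a proportion $O(\eta)$. With $c_d(x):=u(d)c(x/d)$, equivariance gives
\beq\label{old}
[|G-c_d|^2]\le\E_{DX<y\le2DX}\,\nu|G-c|^2+O(\eta).
\eeq

\textbf{Step 1: revealing a few rows.} Let $I=(x_0,x_0+H']$ be a random window of the new frame in $(D\Pi X,2D\Pi X]$. The restriction of $c_d$ to the multiples of $d$ in $I$ will be called the {\em row} $d$. It corresponds to an interval of values of $y$ of length between $H$ and $4H$. So, given $x_0\bmod M'$, each row has at most $e^{5E}$ possible values.

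Put $\theta:=\sqrt\rho$ and $R:=\lceil\eta^{-4}\rceil$. Since $\|\nu\|_\infty\ge1/2$, we have $\rho\ge1/(2H)$, and hence $\theta|B_i|\ge1$. Choose independent {\em batches} $\cL_1,\dots,\cL_R$. Each consists of independent, uniformly random subsets of the $B_i$ of relative size $\theta_i:=\lceil\theta|B_i|\rceil/|B_i|\le2\theta$.

For fixed batches, let $Z_s$ be the random variable (a function of $I$) that records $x_0\bmod M'$ and all rows $d$ having a prime factor in $\cL_1\cup\dots\cup\cL_s$. For $x=x_0+t$, let $\bar c_s(d,x)$ be the conditional expectation of $c_d(x_0+t)$ given $Z_s$. The quantities $V_s:=[|\bar c_s|^2]$ increase with $s$ and lie in $[0,1]$. So for some $s<R$, on average over the batches,
\beq\label{pin}
\E\,[|\bar c_{s+1}-\bar c_s|^2]=\E\,(V_{s+1}-V_s)\le\eta^4.
\eeq

Fix $d$. Each window $W$ in the variable $y$ is cut by the windows $I$ into at most two pieces. On each piece, $\ov{u(d)}\,\bar c_s$ is a convex combination of elements of $\cK_W$, because $Z_s$ determines the piece and the residue of $W$ modulo $M$. Thus Lemmas~\ref{l:sample} and~\ref{l:bias} apply to these functions.

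Put $r:=c_d-\bar c_s$. Since $[\bar c_s\ov r]=0$, we have
\beq\label{pyth}
[|G-\bar c_s|^2]=[|G-c_d|^2]+2\re[G\ov r]-[|r|^2].
\eeq
It remains to show that $[G\ov r]$ is small.

\textbf{Step 2: integers lying on many rows.} Let $V$ be the set of $x$ divisible by exactly two primes of each $B_i$, and by the square of none of them. Put $\tilde w:=\one_V(x)/\sigma(\bB)$. Then $\tilde w\le w_\bB(x/d)$, and
\[
[w_\bB(x/d)-\tilde w]\ll\tau(\bB)+\sum_i1/|B_i|\ll\eta.
\]
By the definition of $\beta(\bB)$,
\beq\label{cov}
|[G\ov r]|\le|[G\ov r\tilde w]|+O(\beta(\bB)+\eta).
\eeq
Each $x\in V$ has exactly $2^n$ divisors $d$. Let $r^\flat(x)$ be the average of $r(d,x)$ over them, and put $r^*(d,x):=2^{-n}\sum_{d'\ne d}r(d',x)$. The functions $G$, $\nu$ and $\tilde w$ depend on $x$ alone. Hence
\beq\label{cs}
|[G\ov r\tilde w]|^2=\big|[G\,\ov{r^\flat}\,\tilde w]\big|^2\le[|r^\flat|^2\tilde w]=[r\,\ov{r^\flat}\,\tilde w]\le\big|[r\,\ov{r^*}\,\tilde w]\big|+4\eta^2.
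\eeq

For $d'\ne d$, let $i$ be the first index at which $d$ and $d'$ have different primes, and let $\ell\in B_i$ be the prime of $d'$. Define
\[
A(d,x):=2^{-n}\sum_{d'\ne d}\theta_i^{-1}\one_{\ell\in\cL_{s+1}}\,r(d',x).
\]
As $r$ does not depend on $\cL_{s+1}$, the average of $A$ over this batch is $r^*$. Only revealed rows occur in $A$, so $A\tilde w$ is $Z_{s+1}$-measurable. Therefore
\[
[r\ov A\tilde w]=[(\bar c_{s+1}-\bar c_s)\ov A\tilde w].
\]
Let $\bB^{(i)}$ be $\bB$ with $B_i$ replaced by $B_i\cap\cL_{s+1}$. Then
\[
|A|\tilde w\le4\sum_i2^{-i}w_{\bB^{(i)}}(x/d),\qquad\sigma(\bB^{(i)})\gg\theta U'^{-n}.
\]
The bound of Lemma~\ref{l:sample} for $\bB^{(i)}$ is $O(n\rho^{1/4}U'^{n/2}+n^2/U)=O(\eta^4)$. By that lemma and the Cauchy--Schwarz inequality,
\[
|[r\ov A\tilde w]|\ll\big([|\bar c_{s+1}-\bar c_s|^2]+\eta^4\big)^{1/2}.
\]
Now \eqref{pin}, \eqref{cov} and \eqref{cs} show that $|[G\ov r]|\ll\beta(\bB)+\eta$ on average over the batches. Fix batches for which this holds. Lemma~\ref{l:bias}(b), with $\lambda\ll n\eta^3$, gives $\E_\bB\beta(\bB)\ll\eta$.

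\textbf{Step 3: the new code.} If $v_\bB(x)\ne0$, then $x$ has a unique divisor $d$, and we put $c'(x):=\bar c_s(d,x)$. Elsewhere, and outside the windows considered, put $c'(x):=0$. The contribution of $c'$ to the error is at most $[|G-\bar c_s|^2]$. By \eqref{old} and \eqref{pyth}, the error is as claimed.

The restriction of $c'$ to $I$ is a function of $Z_s$, and at most $2Rn\theta N$ rows are revealed. So we may take $E'\ll Rn\theta NE$; this exceeds $\log H'$, because $\theta|B_i|\gg P_i^{0.4}$. Also $\|\nu v_\bB\|_\infty\le\|\nu\|_\infty\max d/N$ and $H'\ge H\max d$. The new rate is therefore $O(Rn\theta\rho)\le\rho^{4/3}$.
\end{proof}

\section{Proof of Proposition~\ref{p:dense}}

We use two codes. A very short one is known only on integers with many prescribed prime factors. A longer one serves to extend it to the multiples of large primes.

Choose $\gamma>0$ small in terms of $\fc,\beta_1,\beta_2$, with $e^\gamma<\beta_1$ and $\gamma<1/2$. Let $K$ be given; we may assume that $\cS\cap[2,K]$ is nonempty. In this section implied constants may depend on all these data, and $b$ always lies in $\cS\cap[1,K]$.

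\textbf{Step 1: the two codes.} Let $\vep>0$ be small. Apply Lemma~\ref{l:base} with $Z>K$ large and with $C_0$ large in terms of $\vep$. Put $U_0:=\log H_0$ and $\rho_0:=U_0^{-C_0}$, where $H_0$ is the window length obtained. Then apply Proposition~\ref{p:step} repeatedly, with $\eta_i:=\vep/i^2$ and independent random bins. The $i$-th code has defect $O(\vep)$, expected error $O(\vep)$, and rate at most $\rho_i$, where
\[
\rho_i:=\rho_0^{(4/3)^i},\qquad\log H_i\le U_i,\qquad\exp(i^8)\le U_i\le U_0\exp(\vep^{-4}i^9).
\]
The hypothesis $\rho_{i-1}\le U_i^{-20n_i}$ holds for all $i$ by the choice of $C_0$, since $n_i\ll\log(i/\vep)$.

Let $I\to\infty$ and $S:=I^{10}$; the notation $o(1)$ refers to this limit. We write $(\cD,D,H,\nu)$, $M$, $c_j$ for the $I$-th code, and use the index $S$ for the $S$-th. Let $B_0$ be a further random bin, of width $\gamma$, whose left endpoint $P_0$ satisfies $U_S\le\log P_0<2U_S$. Let $\bB$ consist of $B_0$ and all bins used in the steps $I+1,\dots,S$. Let $P$ be the product of their left endpoints. Then $U_S<\log P\le3U_S$. The primes in the sets $\cP_b$ exceed $H_S$ and all primes in $\bB$, and $\cP_b\cap\cP_1=\emptyset$ for $b\ge2$.

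The tuple $\bB$ has at most $S^2$ members, each with $1/U_{S+1}\le\sigma\le1/U_I$. So $\log(1/\sigma(\bB))$ is at most polynomial in $I$, while $\log(1/\rho_I)\ge(4/3)^I$. Hence:
\beq\label{small1}
\text{for the $I$-th code, the bound in Lemma~\ref{l:sample} is $o(1)$ for $\bB$ and each $\cP_b$.}
\eeq
On the other hand, $\log(1/\rho_S)\ge(4/3)^S$, which is much larger than $U_I$. Thus
\beq\label{small2}
4^S\rho_S(HU_S)^3=o(1).
\eeq

Put $c_j^*(x):=u_j(\ell)c_{j,S}(x/\ell)$ if exactly one $\ell\in B_0$ divides $x$, and $c_j^*(x):=0$ otherwise. Let $\Omega^*:=(\beta_1PDX,\beta_2PDX]$. Let $H^*$ be the power of two in $[HP,2HP)$, and let $M^*:=M_SH^*K!\prod_{\ell\in B_0}\ell$. Divide $\Omega^*$ into {\em long windows} $(x_0,x_0+H^*]$ with $H^*\mid x_0$.

The {\em data} of a long window are the values of all $c_j^*$ within distance $CH^*$ of $x_0$, where $C:=10(1+\max h_j)$. We have $HP/P_0\le H_S\le4^SHP/P_0$. So each $\ell\in B_0$ contributes $O(1)$ windows of the $S$-th code, and $E_S\le2\rho_SH_S$. Given $x_0\bmod M^*$, the data therefore take at most $e^{E^*}$ values, where
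\[
E^*\ll4^S\rho_SHP.
\]

\textbf{Step 2: removing a divisibility condition.} Let $\varphi(p,x)$ be defined for $p\in\cP_b$, with $|\varphi|\ll HU_S$. Assume that on each long window, as a function of $p$ and $x-x_0$, it is determined by the data and by $x_0$ modulo a fixed multiple of $M^*$ coprime to $\cP_b$. We claim that
\beq\label{decouple}
\E_{x\in\Omega^*}\frac1{\sigma(\cP_b)}\sum_{p\in\cP_b}\Big(\one_{p\mid x}-\frac1p\Big)\varphi(p,x)=o(1).
\eeq
Indeed, fix that residue of $x_0$ and one possible value of the data. The average over a long window is then a sum of centred functions of the independent residues $x_0\bmod p$, each of size $O(HU_S/|\cP_b|)$. Since $|\cP_b|\gg P/U_S$, the maximum over all possible data has expectation $o(1)$, by \eqref{bern} and \eqref{small2}.

\textbf{Step 3: choosing the bins.} We drop the index $j$ until Step~6. For $p\in\cP_b$ and $bp\mid x$, put $c_{bp}(x):=u(bp)c(x/(bp))$. Define
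\[
[\varphi]_b:=\E_{x\in\Omega^*}\,\nu(x)\,b\one_{b\mid x}\frac1{\sigma(\cP_b)}\sum_{p\in\cP_b,\ p\mid x}\varphi(p,x).
\]
Let $w':=w_{\cP_1}$ if $b\ge2$, and $w':=\sum_{b'\ge2}w_{\cP_{b'}}$ if $b=1$. We claim that the bins can be chosen so that, for all $b$ and $j$,
\beq\label{choice}
[|G-c_{bp}|^2(1+v_\bB+w')]_b+[|G-c^*|^2v_\bB]_b\ll\sqrt\vep.
\eeq
Substituting $x=bpy$ in the first term and $x=\ell y$ in the second, we bound them by constant multiples of
\begin{align*}
&\E_{DX<y\le2DX}\,\nu|G-c|^2(1+w_\bB+w'),\\
&\E_{D_SX<y\le2D_SX}\,\nu_S|G-c_S|^2w_{\cP_b}.
\end{align*}

The function $c$ does not depend on $\bB$, and $\E_\bB w_\bB$ is bounded in $L^2(\nu)$ by Lemma~\ref{l:bias}(a). Neither $c$ nor $c_S$ depends on $B_0$. Given the other bins, a prime belongs to $\cP_b$ with probability $O(1/U_S)$, while $\sigma(\cP_b)\gg1/U_S$. Hence
\[
\E_{B_0}w_{\cP_b}(y)\ll\#\{p\mid y:\ U_S<\log p\le4U_S\},
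\]
which is bounded in $L^2(\nu)$ and in $L^2(\nu_S)$. By the Cauchy--Schwarz inequality, both terms in \eqref{choice} have expectation $O(\sqrt\vep)$. This proves the claim, and we fix the bins accordingly.

\textbf{Step 4: decoding along progressions.} Let $p\in\cP_b$. For any multiple $x$ of $b$, put
\[
\hat y(x):=(x/b)\,p^{-1}\bmod M.
\]
The multiples of $b$ split into {\em strings} $x_1,\,x_1+bp,\,\dots,\,x_1+(H-1)bp$ with $\hat y(x_1)\equiv1\pmod H$. On each string, define $\hat A_{bp}:=u(bp)a$, where $a\in\cC(\hat y(x_1)-1)$ minimizes the sum of
\[
\nu v_\bB\,|u(bp)a-c^*|^2
\]
over the string. Ties are broken by a fixed rule. On a long window, $\hat A_{bp}$ is determined by the data and by $x_0\bmod M^*$. It does not involve $x_0\bmod p$.

A string made of multiples of $p$ is $bpW$ for a window $W$, and there $c_{bp}$ is one of the competitors. So \eqref{choice} gives
\[
[|\hat A_{bp}-c_{bp}|^2v_\bB]_b\le4\,[|c_{bp}-c^*|^2v_\bB]_b\ll\sqrt\vep.
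\]
On $W$, the function $|\hat A_{bp}-c_{bp}|^2$ is a combination of four products $a\ov{a'}$ with $a,a'\in\cK_W$. By \eqref{small1}, we may first remove the weight $v_\bB$ and then insert the weight $w'$. With \eqref{choice}, we obtain for large $I$
\beq\label{decode}
[|G-\hat A_{bp}|^2(1+w')]_b\ll\sqrt\vep.
\eeq

\textbf{Step 5: a single function.} Let $b\ge2$. Compare both $\hat A_{bp}$ and $\hat A_{p'}$ with $G$, using \eqref{decode} for $b$ and for $1$. This gives
\[
\E_{x\in\Omega^*}\frac1{\sigma(\cP_1)}\sum_{p'\in\cP_1,\ p'\mid x}\varphi(p',x)\ll\sqrt\vep,
\]
where
\[
\varphi(p',x):=\nu(x)\,b\one_{b\mid x}\,v_{\cP_b}(x)\,|\hat A_{bp}(x)-\hat A_{p'}(x)|^2
\]
and $p$ is the unique prime of $\cP_b$ dividing $x$. By \eqref{decouple}, we may replace $\one_{p'\mid x}$ by $1/p'$. Put
\[
A(x):=\frac1{\sigma(\cP_1)}\sum_{p'\in\cP_1}\frac{\hat A_{p'}(x)}{p'}.
\]
Jensen's inequality gives $[|\hat A_{bp}-A|^2]_b\ll\sqrt\vep$. Using \eqref{decode} and the bound on the defect, we conclude that
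\beq\label{GA}
\E_{x\in\Omega^*}\,\nu^\circ(x)\,b\one_{b\mid x}\,w_{\cP_b}(x)\,|G(x)-A(x)|^2\ll\sqrt\vep\qquad(b\ge2).
\eeq

\textbf{Step 6: the correlation.} Let $b\ge2$. Choose $d\in\cD$ and $p\in\cP_b$ with weights proportional to $1/d$ and $1/p$, and put $q:=dbp$. Substitute $x=qm$, and use equivariance and \eqref{corrG}. The quantity
\beq\label{lifted}
\E_d\E_p\,\ov{g(q)}\ \E_{x\in\Omega^*}\,q\one_{q\mid x}\,e(\alpha x/q)\prod_jG_j(x+h_jq)
\eeq
is then within $C_1\gamma+O(\vep)$ of $\fc$, where $C_1$ depends only on $\beta_1,\beta_2$. We choose $\gamma$ so that $(C_1+10)\gamma\le|\fc|/4$. Since
\[
\E_d\E_p\,q\one_{q\mid x}=\nu^\circ(x)\,b\one_{b\mid x}\,w_{\cP_b}(x),
\]
\eqref{GA} allows us to replace each $G_j$ by $A_j$ in \eqref{lifted}, with an error $O(\vep^{1/4})$.

Suppose that $\alpha$ is irrational, and fix $d$. Let $\Pi_b$ be the product of the primes in $\cP_b$, and write $x_0=r+M^*\Pi_bt$ with $0\le r<M^*\Pi_b$. For each $r$, the number $\vartheta:=\alpha tM^*/(db)$ is equidistributed modulo $1$ as $X\to\infty$. Given $r$ and one possible value of the data, the contribution of a long window has the form
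\[
\sum_{p\in\cP_b}z_p\,e(\vartheta\Pi_b/p),\qquad|z_p|\ll1/|\cP_b|.
\]
Write $\vartheta=a/\Pi_b+\vartheta'$, with $a$ uniform modulo $\Pi_b$ and $0\le\vartheta'<1/\Pi_b$. The variables $e(a/p)$ are independent and centred. As in Step~2, the maximum over all possible data has expectation $o(1)$. Hence $|\fc|\le|\fc|/4+O(\vep^{1/4})+o(1)$, which is absurd. So $\alpha=0$.

Now \eqref{decouple} removes the factor $p\one_{p\mid x}$. Making the weights of $p$ uniform costs at most $10\gamma$. So, for small $\vep$ and large $I$,
\[
\Big|\E_d\,\E_{p\in\cP_b}\,\ov{g(dbp)}\ \E_{x\in\Omega^*}\,db\one_{db\mid x}\prod_jA_j(x+h_jdbp)-\fc\Big|\le\frac{|\fc|}3.
\]
Fix a large $X$. Choose $d$ at random, and let $x_1$ be a uniformly random multiple of $dK!$ in $\Omega^*$. The random tuple of functions
\[
n\mapsto\ov{u_j(d)}\,A_j(x_1+dn)
\]
has the required property.\qed

\section{Proof of Proposition~\ref{p:nil}}\label{s:nil}

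The measures $\pi_i$ must detect that $g$ is non-pretentious, while the multiples of a random $b$ must still resemble typical integers.

\begin{Lemma}\label{l:mild}
For each large $i$ there is a random integer $b=b'\ell\in\cS$, taking finitely many values and having no prime factor $\le i$, with the following properties.

{\rm(a)} The prime $\ell$ is independent of $b'$. It is chosen in $(e^U,e^{2U}]$ with weight proportional to $1/\ell$, for some $U\ge i$.

{\rm(b)} The function $\omega(x):=\E\,b\one_{b\mid x}$ has mean square $O(1)$, uniformly in $i$.

{\rm(c)} We have $\E\,\ov{g(b)}\chi(b)\Theta(\log b)\ll i^{-1/2}$ for all characters $\chi$ modulo $i!$ and all $\Theta:\R\to\U$ with Lipschitz constant at most $\sqrt i$.
\end{Lemma}

\begin{proof}
Given finitely many numbers $\kappa_p\in[0,1]$ with $p>i$, form a random squarefree $b'$ by including each $p$ independently with probability $\kappa_p/p$. Then $\E\,b'\one_{b'\mid x}$ has mean square at most $\exp(\sum\kappa_p^2/p)$. For $\psi(n)=\psi_{\chi,t}(n):=\ov{g(n)}\chi(n)n^{it}$, we have
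\beq\label{euler}
\E\,\psi(b')=\exp\Big(-\sum_p\frac{\kappa_p(1-\psi(p))}p+O\Big(\sum_p\frac{\kappa_p^2}{p}\Big)\Big).
\eeq
We first arrange that $|\E\,\psi_{\chi,t}(b')|\le1/i$ for all $\chi$ modulo $i!$ and $|t|\le i$.

Let $L_Y:=\sum_{i<p\le Y}1/p$. Call $(\chi,t)$ {\em exceptional} for $Y$ if
\[
\sum_{i<p\le Y}\frac{1-\re\psi_{\chi,t}(p)}p\le\frac{L_Y}{50}.
\]
If two pairs are exceptional, then the average of $\chi\ov{\chi'}(p)p^{i(t-t')}$, with weights $1/p$, has real part at least $1/2$. By the prime number theorem in progressions, $\chi=\chi'$ and $t-t'=o(1)$ as $Y\to\infty$. So, along a sequence of $Y$, all exceptional pairs converge to a single pair $(\chi_*,t_*)$.

Take $\psi=\psi_{\chi_*,t_*}$. As $g$ is non-pretentious, $\sum|1-\psi(p)|^2/p=\infty$. Choose a finite set of primes above $i$, on which $\operatorname{Im}\psi(p)$ does not change sign, such that $V:=\sum|1-\psi(p)|^2/p$ is very large. On this set put $\kappa_p:=s|1-\psi(p)|/V$, where $0\le s\le10i$. Then $\sum\kappa_p^2/p\le100i^2/V$, and \eqref{euler} equals $\exp(-sz+O(i^2/V))$. The numbers $1-\psi(p)$ lie in one quadrant of the right half-plane, so $\re z\ge0$ and $|z|\ge1/2$. Choosing $s$ uniformly in $[0,10i]$ gives a random $b_1$ with $|\E\,\psi_{\chi,t}(b_1)|<1/i$ at $(\chi_*,t_*)$, and hence near this pair.

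Next take $Y$ large in our sequence. Form $b_2$ from the remaining primes in $(i,Y]$, with $\kappa_p:=100\log(2i)/L_Y$. By \eqref{euler}, $|\E\,\psi_{\chi,t}(b_2)|\le1/i$ at all pairs that are not exceptional. So $b':=b_1b_2$ has the required property. Moreover, (b) holds for every large $U$.

For (c), let $\phi$ be a Schwartz function of integral $1$ whose Fourier transform is supported in $[-1,1]$. Replace $\Theta$ by its convolution with $i\phi(i\,\cdot)$, at the cost $O(i^{-1/2})$. Put
\[
\tilde\Theta(s):=\E\,\ov{g(b')}\chi(b')\Theta(s+\log b').
\]
By Plancherel's theorem, $\int_U^{2U}|\tilde\Theta|^2\ll U/i^2+o(U)$ as $U\to\infty$, uniformly in $\Theta$. By the prime number theorem, $\E|\tilde\Theta(\log\ell)|\ll1/i$ for large $U$.
\end{proof}

Let $\pi_i$ be the law of $b$. We will use three known results. Limits as $P\to\infty$ are taken along an ultrafilter on the given sequence $(P_n)$.

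(F1) {\em The inverse theorem} \cite{Gr-Ta-Zi}. A bounded function on $[1,P]$ whose Gowers $U^{k+1}$-norm is bounded below correlates with a nilsequence of degree at most $k$ and bounded complexity.

(F2) {\em Primes and integers.} Call $D(n)=\int\prod_{j\le J}\varphi_j(T^{a_jn}x)\,d\mu$ a {\em correlation sequence}, where $T$ preserves the probability measure $\mu$, $|\varphi_j|\le1$ and $|a_j|\le J$. For each $J$, $\gamma$ and $\delta$ there is $W$ such that, for large $P$ and all such $D$, the averages of $D$ over the primes in $(P,e^\gamma P]$ and over the integers coprime to $W$ in that interval differ by at most $\delta$. This is the Gowers uniformity of the primes \cite{Gr-Ta1}, \cite{Gr-Ta3}, \cite{Gr-Ta-Zi}, combined with \cite[Lemma~3.5]{Fr-Ho-Kr}. Products of correlation sequences are correlation sequences. Hence, if $D$ is a linear combination of them with $J$ and the sum of the moduli of the coefficients bounded, then
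\beq\label{primes}
\E_p|D(p)|^2\le\delta+C_\delta\,\E_n|D(n)|^2
\eeq
on that interval, with $C_\delta$ depending only on $\delta$, $\gamma$ and these bounds.

(F3) {\em Equidistribution on nilmanifolds} \cite[Theorems~8.6 and~10.2]{Gr-Ta2}, used for squares only; see \cite[Appendix~D]{Gr-Ta-Zi} for the limit form. Call a polynomial $\Z^2\to\R/\Z$ {\em major} if each coefficient of degree $j\ge1$ is within $O(P^{-j})$ of a rational with bounded denominator. Let $\varphi:\Z^2\to G$ be a polynomial sequence of bounded degree, and let $G/\Gamma$ be a fixed nilmanifold.
\begin{itemize}
\item Suppose that $\varphi\Gamma$ is not $\delta$-equidistributed on a fixed residue class in a square of side $\asymp P$ inside $[1,O(P)]^2$. Then $\eta\circ\varphi$ is major for some nontrivial horizontal character $\eta$ in a finite set depending only on $\delta$, $G/\Gamma$ and the degree.
\item We can write $\varphi=\varphi^{\rm sm}\varphi'\varphi^{\rm rat}$. On $[1,O(P)]^2$, the sequence $\varphi^{\rm sm}$ is bounded and $O(1/P)$-Lipschitz. The sequence $\varphi^{\rm rat}$ takes rational values of bounded height, and $\varphi^{\rm rat}\Gamma$ has a fixed period $q$. Finally, $\varphi'$ lies in a fixed rational subgroup $G'$, and $\eta\circ\varphi'$ is not major for any nontrivial horizontal character $\eta$ of $G'$.
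\end{itemize}

\begin{proof}[Proof of Proposition~\ref{p:nil}]
Fix $\delta_0>0$, and work in the ultraproduct of the spaces $L^2([1,CP])$, where $C:=4+4\max h_j$. Project $A_j$ onto the closure of the nilsequences of degree at most $k$ and bounded complexity. This subspace is preserved by truncation to $\U$, so the projection is $\U$-valued. By (F1),
\[
A_j=A_j^{\rm nil}+A_j^{\rm sml}+A_j^{\rm unf}.
\]
Here $A_j^{\rm nil}$ is a nilsequence of bounded complexity, both $A_j^{\rm nil}$ and $A_j^{\rm nil}+A_j^{\rm sml}$ are $\U$-valued, $\|A_j^{\rm sml}\|_2\le\delta_0$, and the $U^{k+1}$-norm of $A_j^{\rm unf}$ tends to $0$.

\textbf{Step 1: the uniform and small parts.} For fixed $b$, the sequence
\[
n\mapsto\E_{y\le P/b}\prod_jA_j(by+h_jbn)
\]
is, in the relevant range, a bounded multiple of a correlation sequence on a cyclic group. If one factor is replaced by $A_j^{\rm unf}$, its mean square tends to $0$ by the generalized von Neumann inequality. By \eqref{primes}, the uniform parts do not affect $v_b$.

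By Lemma~\ref{l:mild}(b), the small parts change $\sum_b\pi_i(b)v_b$ by
\[
\ll\sum_j\E_{x\le CP}\,\omega(x)|A_j^{\rm sml}(x)|\ll\delta_0.
\]
So it suffices to prove that
\beq\label{goal}
\lim_{i\to\infty}\lim_{P\to\infty}\E_{b\sim\pi_i}\E_{p\in\cP_b}\,\ov{g(bp)}\,\E_{y\le P/b}\Psi(by,bp)=0,
\eeq
where $\Psi(x,d):=\prod_jA_j^{\rm nil}(x+h_jd)$.

Write $\Psi(v)=F(\varphi(v)\Gamma)$ for $v\in[1,4P]^2$, and factorize $\varphi$ by (F3). On a class $v\equiv a\pmod q$, the function
\[
z\mapsto F\big(\varphi^{\rm sm}(v)\,z\,\varphi^{\rm rat}(a)\Gamma\big)
\]
is Lipschitz on $G'/\Gamma_a$, for a lattice $\Gamma_a$ commensurable with $G'\cap\Gamma$. Let $\Psi^{\rm maj}(v)$ be its integral, and put $\Psi^{\rm min}:=\Psi-\Psi^{\rm maj}$. On each class, $\Psi^{\rm maj}(v)$ is a fixed Lipschitz function of $v/P$, up to $o(1)$. For large $i$, the integer $b$ is coprime to $q$.

\textbf{Step 2: the major part.} As $P\to\infty$, the average
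\[
\E_{p\in\cP_b}\,\ov{g(p)}\,\E_{y\le P/b}\Psi^{\rm maj}(by,bp)
\]
tends to a function of $b\bmod q$ and $\log b$. By the prime number theorem, this function is bounded and Lipschitz in the second variable. Expand it in characters modulo $q$. Its contribution to \eqref{goal} vanishes by Lemma~\ref{l:mild}(c).

\textbf{Step 3: the minor part.} We claim that for each $\delta>0$ there is $K_\delta$ with the following property. Let $\mathcal R\subset[1,2P/b_2]^2$ be a box with sides $\gg P/b_2$, where $b_2$ is fixed. Then all but $K_\delta$ integers $b_1\in[b_2/2,2b_2]$ satisfy
\beq\label{katai}
\lim_{P\to\infty}\Big|\E_{v\in\mathcal R}\,\Psi^{\rm min}(b_1v)\ov{\Psi^{\rm min}(b_2v)}\Big|\le\delta.
\eeq
Suppose that \eqref{katai} fails. Cut $\mathcal R$ into residue classes modulo $q$ and into small squares, on which $\varphi^{\rm sm}(b_1v)$ and $\varphi^{\rm sm}(b_2v)$ are almost constant. On one piece, a Lipschitz function of integral zero has average $\gg\delta$ along $(\varphi'(b_1v),\varphi'(b_2v))$. By (F3), the polynomial
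\[
\eta_1(\varphi'(b_1v))+\eta_2(\varphi'(b_2v))
\]
is major for some pair $(\eta_1,\eta_2)\ne(0,0)$ in a finite set independent of $b_1,b_2$. Suppose that the same pair occurred for $b_1$ and for $b_1'\ne b_1$. Subtracting multiplies the coefficients of degree $j$ of $\eta_1\circ\varphi'$ by $b_1^j-b_1'^{\,j}\ne0$. Hence $\eta_1\circ\varphi'$ would be major, so $\eta_1=0$, and then also $\eta_2=0$. This proves the claim.

Now condition on $b'$ and on the bin of width $\delta$ containing $\ell$; the two incomplete bins are negligible. At the cost $O(\delta/\gamma)$, we may use the same ranges of $p$ and $y$ for all remaining values of $b$. Put
\[
D(n):=\E_\ell\,\ov{g(b)}\,\E_y\Psi^{\rm min}(by,bn).
\]
Fix $\delta_1>0$, and approximate the Lipschitz functions in $\Psi^{\rm maj}$ by trigonometric polynomials. Then $D$ is within $\delta_1$ of a sequence to which \eqref{primes} applies, with bounds independent of $b'$, the bin and $\delta$. Hence
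\[
\E_p|D(p)|^2\ll\delta_1+C_{\delta_1}\E_{y,n}\Big|\E_\ell\,\ov{g(b)}\,\Psi^{\rm min}(by,bn)\Big|^2+o(1),
\]
where the approximation is taken fine enough for the first term to absorb its error. Expand the square. The number of primes in the bin tends to infinity with $i$, so by \eqref{katai} the last average is at most $\delta+o(1)$ as $i\to\infty$. Letting $\delta\to0$ and then $\delta_1\to0$ proves \eqref{goal}. Since $\delta_0$ was arbitrary, the proposition follows.
\end{proof}

\section{Proof of Corollaries~\ref{c:real} and~\ref{c:furst}}

We start with an observation. Let $a\ne b$ be nonnegative integers, and suppose that $f^a\ov f^{\,b}$ is pretentious. Then $\sum_p(1-|f(p)|)/p<\infty$, and consequently $f^{|a-b|}$ is pretentious.

\begin{proof}[Proof of Corollary~\ref{c:furst}]
Consider a monomial on $\U^\N$, of total degree $a$ in the coordinates and $b$ in their conjugates. The map $x\mapsto\zeta x$ multiplies it by $\zeta^{a-b}$. If this number is not $1$, then $f^a\ov f^{\,b}$ is non-pretentious. By Theorem~\ref{t:main}, the monomial then has integral zero for every Furstenberg measure. The monomials span a dense subspace of $C(\U^\N)$.
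\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:real}]
For real $f$ and odd $k$, we have $f^k=f^{(k+1)/2}\ov f^{\,(k-1)/2}$. So $f^k$ is non-pretentious, and Theorem~\ref{t:main} applies.

For the sign patterns we also need the correlations of order two. By \cite{OAI}, \eqref{elliott} holds for $k=2$ provided that, for each $\chi$, the sum in \eqref{nonpret} over $p\le N$ tends to infinity uniformly in $|t|\le N$. For real non-pretentious $f$, this is the case by \cite[Appendix~C]{Ma-Ra-Ta}. It remains to expand $\prod_{j=0}^2\frac12(1\pm f(n+j))$.
\end{proof}

\section{Miscellanea}

\subsection{Prime factors of consecutive integers}
Let $\Omega(n)$ now denote the number of prime factors of $n$, counted with multiplicity. If $\theta\notin\Z$, then $e(\theta\,\Omega(n))$ is non-pretentious. So Theorem~\ref{t:main} and Weyl's criterion give two equidistribution statements, both for natural density.

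If $q_1,\dots,q_k$ are pairwise coprime, then $(\Omega(n+j)\bmod q_j)_{j\le k}$ is equidistributed in $\prod_j\Z/q_j\Z$. If $1,\theta_1,\dots,\theta_k$ are rationally independent and $\alpha$ is irrational, then
\[
\big(n\alpha,\ \theta_1\Omega(n+1),\ \dots,\ \theta_k\Omega(n+k)\big)
\]
is equidistributed modulo $1$.

\subsection{The Liouville function and smooth neighbours}
Theorem~\ref{t:func} allows the functions to vary with the scale. Let $P^+(n)$ be the largest prime factor of $n$. For $\theta>0$, the indicator of $\{n:P^+(n)\le N^\theta\}$ is $1$-equivariant. The Liouville function $\boldsymbol\lambda$ is non-pretentious. Applying the theorem on $(N/2^{i+1},N/2^i]$ for each fixed $i$, we obtain, for all $k$ and all $\theta_1,\dots,\theta_k>0$,
\[
\lim_{N\to\infty}\frac1N\sum_{n\le N}\boldsymbol\lambda(n)\prod_{j=1}^k\one_{P^+(n+j)\le N^{\theta_j}}=0.
\]

\end{document}
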